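\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newcommand{\la}{\lambda}\newcommand{\rd}{\partial}\newcommand{\ls}{\lesssim}
\newcommand{\D}{\mathbf D}\newcommand{\T}{\mathbf T}\newcommand{\Lg}{\mathsf L}
\newcommand{\cP}{\mathcal P}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathsf m}\newcommand{\fe}{\mathfrak e}\newcommand{\fn}{\mathfrak n}
\newcommand{\hn}{\widehat\nu}\newcommand{\hl}{\widehat\lambda}\newcommand{\C}{\mathbb C}

\begin{document}
\title[Rotational instability for radial CSS]{Blow-up manifolds and rotational instability for the radial self-dual Chern--Simons--Schr\"odinger equation}
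\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim, Kwon, and Oh constructed curves of radial data near the ground state of the self-dual Chern--Simons--Schr\"odinger equation, each containing at least one blow-up datum. We show that each curve contains exactly one. Every other datum on the curve gives a global scattering solution, whose soliton turns by the angle $\pm\pi$ instead of collapsing. The blow-up rate is $(T-t)/|\log(T-t)|$, which corrects the power of the logarithm stated in that work. More generally, near any radial $H^s$ solution with this rate, $s>1$, of arbitrary charge, blow-up persists exactly on a $C^1$ hypersurface, and the solutions on its two sides rotate in opposite directions. No $H^s$ solution collapses with a larger scale. This fails for $s=1$, where we construct the rates $(T-t)/|\log(T-t)|^{\alpha}$ for all $\frac12<\alpha<1$. The proof rests on a nonlocal modulation law valid for all concentrated finite energy solutions.
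\end{abstract}
\maketitle

\section{Introduction}

We study radial solutions of the self-dual Chern--Simons--Schr\"odinger equation of Jackiw and Pi \cite{JP}. This is an $L^2$-critical equation with the static solutions
\[
Q_\zeta(r)=\frac{\sqrt8\,\zeta}{|\zeta|^2+r^2},\qquad \zeta=\la e^{i\gamma}\in\C\setminus\{0\},
\]
obtained from the ground state $Q=Q_1$ by scaling and phase rotation. Kim, Kwon, and Oh \cite{KKO1} found smooth finite energy data near $Q$ whose solutions blow up. They select one real parameter by a connectedness argument. This does not show that the selected value is unique, and it does not describe the solutions for the other values. Even the existence of one family of solutions exhibiting instability is posed there as an open question.

We determine the dynamics for all values of the parameter. The quantity $\zeta|\log|\zeta||$ moves in $\C$ with nearly constant velocity. Blow-up occurs when it hits the origin. Otherwise it passes on one side, and the phase of the soliton turns by $\pm\pi$.

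\subsection{The self-dual Chern--Simons--Schr\"odinger equation}
For radial fields in Coulomb gauge the equation is
\begin{equation}\tag{CSS}\label{CSS}
i\rd_tu+\Delta u-\Big(A_t+\frac{A_\theta^2}{r^2}\Big)u+|u|^2u=0,
\end{equation}
where $A_\theta=A_\theta[u]=-\frac12\int_0^r|u|^2r'dr'$ and $A_t=-\int_r^\infty A_\theta|u|^2\frac{dr'}{r'}$. Let $\D_u=\rd_r-A_\theta[u]/r$. The $L^2$-norms of $u$ and $\D_uu$ are conserved (charge and energy), and $\D_{Q_\zeta}Q_\zeta=0$. The linearization of $u\mapsto\D_uu$ and its real adjoint are
\[
L_uf=\D_uf+\frac ur\int_0^r\Re(\bar uf)r'dr',\qquad L_u^*f=\D_u^*f+u\int_r^\infty\Re(\bar uf)dr',
\]
and \eqref{CSS} is equivalent to $\rd_tu=-iL_u^*\D_uu$.

When the energy is small compared with $\|\rd_ru\|_{L^2}^2$, the solution is close in $\dot H^1$ to a soliton $Q_{\zeta(t)}$, and $\la(t)=|\zeta(t)|\sim\|\rd_ru(t)\|_{L^2}^{-1}$. The parameter $\zeta(t)$ is fixed in Proposition~\ref{prop:dec}.

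\subsection{Known results}
Liu--Smith \cite{LS} proved scattering below the charge of $Q$, and Li--Liu \cite{LL} treated the threshold. For equivariance indices $m\ge1$, Kim--Kwon \cite{KK1} discovered the rotational instability of pseudoconformal blow-up along a one-sided curve of solutions. In \cite{KK2} they constructed a codimension one set of blow-up data, a Lipschitz manifold when $m\ge3$. They conjectured that the nearby solutions off such a manifold rotate instead of blowing up; see also \cite[Remark~1.11]{Kim}. Kim \cite{Kim} proved that all $H^3$ blow-up is pseudoconformal when $m\ge1$. A similar rotation was predicted for the Landau--Lifshitz--Gilbert equation in \cite{BW}.

In the radial case, Kim--Kwon--Oh \cite{KKO2} proved that every $H^1$ solution blowing up at a finite time $T$ satisfies
\begin{equation}\label{eq:SR}
u(t)-Q_{\zeta(t)}\to u^*\in H^1\ \text{ in }L^2,\qquad \la(t)\ls(T-t)|\log(T-t)|^{-1/2}.
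\end{equation}
In \cite{KKO3} they constructed the rates $(T-t)^p/|\log(T-t)|$ for $p>1$. These papers leave open whether the exponent $\frac12$ is sharp and whether $p=1$ occurs.

\subsection{Main results}
All solutions are radial. We use the profile of \cite{KKO1},
\[
P(\cdot;b,\eta)=Q+\chi_{B_1}\big(-ib\tfrac{r^2}4Q-\eta\rho\big),\qquad B_1=b^{-1/2}|\log b|.
\]
Here $\rho$ is real and smooth, $L_Q\rho=\frac r2Q$, and $|(r\rd_r)^k\rho|\ls_kr^2Q$; see \cite[Lemma~3.1]{KKO1}.

\begin{thm}[Dynamics near the ground state]\label{thm:1}
Let $s>1$. There are $b^*>0$ and a $C^1$ function $\eta^*(b,\varepsilon_0)=o(b)$, defined for $0<b<b^*$ and $\|\varepsilon_0\|_{H^s}<b|\log b|^{-2}$, with the following properties. Let $|\eta|\le b$, and let $u$ be the solution with data $P(\cdot;b,\eta)+\varepsilon_0$.
\begin{itemize}
\item (Blow-up) If $\eta=\eta^*$, then $u$ blows up at a finite time $T$, and for some $\ell\in\C\setminus\{0\}$ and $u^*\in H^1$,
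\[
u(t)-Q_{\ell(T-t)/|\log(T-t)|}\to u^*\quad\text{in }L^2\text{ as }t\to T.
\]
\item (Scattering) If $\eta\ne\eta^*$, then $u$ exists for all $t\ge0$ and scatters in $L^2$.
\item (Rotation) There is $\T=(1+o(1))/(b-i\eta)$ such that $\Im\T$ has the sign of $\eta-\eta^*$, and for all $t\le|\log b|/b$ in the forward lifespan,
\[
\zeta(t)=(1+o(1))\,(b-i\eta)|\log b|\,\frac{\T-t}{|\log(b^2|\T-t|)|}.
\]
\end{itemize}
The terms $o(1)$ and $o(b)$ are uniform as $b\to0$.
\end{thm}

The next theorem has no smallness assumption.

\begin{thm}[Blow-up manifolds at arbitrary charge]\label{thm:2}
Let $s>1$, and suppose that the solution with data $u_0\in H^s$ blows up at a time $T\in(0,\infty)$. Then the limit
\begin{equation}\label{eq:ell}
\ell=\lim_{t\to T}\zeta(t)\frac{|\log(T-t)|}{T-t}\in\C
\end{equation}
exists. If $\ell\ne0$, there are $\theta>0$, a neighborhood $\mathcal O$ of $u_0$ in $H^s$, a $C^1$ hypersurface $\mathcal M\ni u_0$ dividing $\mathcal O$ into two open sets $\mathcal O_\pm$, and a map $\T:\mathcal O\to\C$ such that:
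\begin{itemize}
\item (Blow-up) On $\mathcal M$, $\T$ is real, and the solution blows up at time $\T$ with a nonzero limit \eqref{eq:ell}.
\item (Instability) On $\mathcal O_\pm$, we have $\pm\Im\T>0$, and the solution exists on $[0,T+\theta]$.
\item (Rotation) As the datum tends to $u_0$ and $t$ tends to $T$ within the lifespan, $\T\to T$ and
\begin{equation}\label{eq:rot}
\zeta(t)=(\ell+o(1))\frac{\T-t}{|\log|\T-t||}.
\end{equation}
\end{itemize}
\end{thm}

\begin{thm}[Failure at $s=1$]\label{thm:3}
For each $\alpha\in(\frac12,1)$ there are data arbitrarily close to $Q$ in $H^1$ whose solutions blow up in finite time with $\zeta(t)=(\ell+o(1))(T-t)|\log(T-t)|^{-\alpha}$ for some $\ell\neq0$.
\end{thm}

\subsubsection*{Comments on the theorems}\

1. \emph{Comparison with \cite{KKO1}.} Up to scaling and phase, Theorem~1.1 of \cite{KKO1} concerns $\|\varepsilon_0\|_{H^3}<b^3$ and produces some $|\eta|<b/(2|\log b|)$ leading to blow-up. Theorem~\ref{thm:1} covers all these data. The proof here does not use that theorem.

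2. \emph{The power of the logarithm.} The rate is stated in \cite{KKO1} as $(T-t)/|\log(T-t)|^2$. The discrepancy comes from one constant. Section~4 of that paper defines, with inner products over $\mathbb R^2$,
\[
c_b=\frac{(\Lambda(yQ),yQ)}{(yQ\chi_{B_0},yQ)},\qquad B_0=b^{-1/2},\quad\Lambda=1+y\rd_y,
\]
and evaluates it as $2/|\log b|$ to leading order. The numerator is $8\pi$ and the denominator is $16\pi\log B_0+O(1)$, so in fact $c_b\approx1/|\log b|$. With this value, their law $b_s+b^2+c_bb^2=0$ gives the rate of Theorem~\ref{thm:1}. In particular the endpoint $p=1$ of \cite{KKO3} occurs, with smooth data.

3. \emph{Rotational instability.} For $\Im\T\ne0$, formula \eqref{eq:rot} says that the phase turns by $\operatorname{sgn}(\Im\T)\pi$ on the time scale $|\Im\T|$, after which the soliton expands again. This is the radial counterpart of the conjecture in \cite{KK2}.

4. \emph{Sharpness.} By Theorem~\ref{thm:3}, the limit \eqref{eq:ell} requires $s>1$, and the exponent $\frac12$ in \eqref{eq:SR} cannot be increased. We make no claim about the solutions near a blow-up solution with $\ell=0$.

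\subsection{Strategy of the proof}
We work at the level of the energy and construct no modified profile.

1. \emph{The resonance.} By the conjugation identity of \cite{KK2,KKO1}, $\D_uu$ solves a linear Schr\"odinger equation with a zero resonance $h$. Near the soliton it is, on time average, a multiple of $\zeta'h$. To prove this, and to control the linearized flow, we use the spectral theory and the transference operator of Krieger--Schlag--Tataru \cite{KST}. Such tools were used for Schr\"odinger maps in \cite{BT,BPT}.

2. \emph{A modulation law.} We test $\D_uu$ against $he^{ir^2/4(w-t)}$, where $w$ is a complex time. This gives a nonlocal equation for $\zeta$, in which the data enter through one holomorphic function $F(w)$. Similar logarithmic operators govern the harmonic map heat flow \cite{BHK,DPW}.

3. \emph{Integration.} The two main terms of the law cancel when $\zeta$ moves straight towards the origin. As a result, $\zeta'|\log\la|$ follows the boundary values of $F$. These are continuous for $H^s$ data, but may be unbounded for $H^1$ data. A similar cancellation for the linearized flow gives the $C^1$ manifold. Scattering follows from the pseudoconformal vector field.

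\subsection{Notation}
When no measure is displayed, $\int f=\int_0^\infty f\,rdr$. We write $\|f\|=(\int|f|^2)^{1/2}$ and $\Delta_1=\Delta-r^{-2}$. Sobolev norms of $\D_uu$ are those of its $1$-equivariant extension. For functions of time, $\|f\|_I=|I|^{-1/2}\|f\|_{L^2(I)}$. The smooth cutoff $\chi$ equals $1$ for $r\le1$ and $0$ for $r\ge2$, and $\chi_R=\chi(\cdot/R)$. We set $\Lg=|\log\la|$, and $\zeta_k,\la_k,\Lg_k$ are the values at a time $t_k$. Implicit constants may depend on a fixed large number $M$.

\subsection*{Organization of the paper}
Section~\ref{sec:2} contains the fixed-time estimates and Section~\ref{sec:3} the dispersive ones. We derive the modulation law in Section~\ref{sec:4}, integrate it in Section~\ref{sec:5}, and prove the theorems in Section~\ref{sec:6}.

\section{Decomposition of solutions}\label{sec:2}

\subsection{The conjugated equation}
Put $u_1=\D_uu$, $v=u_1/(\sqrt2\,i)$, $V=\int_r^\infty\Re(\bar uu_1)dr'$ and $A_u=\D_u-\frac1r$. The conjugation identity \cite[Section~2]{KKO1} reads
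\begin{equation}\label{eq:conj}
i\rd_tv=(A_u^*A_u+V)v,\qquad A_u^*A_u=-\Delta+r^{-2}(1+A_\theta)^2-\tfrac12|u|^2.
\end{equation}
Since $\rd_r\big((1+A_\theta)^2+\frac12r^2|u|^2\big)=r^2\Re(\bar uu_1)$, we have $A_u^*A_u+V=-\Delta_1+W$, where
\[
W=-|u|^2+\mathcal I\Re(\bar uu_1),\qquad\mathcal If(r)=\int_0^\infty\min\{1,(r'/r)^2\}f(r')dr'.
\]

We use the local theory of \cite[Section~2]{LS}, a contraction argument in $L^\infty_tL^2\cap L^4_{t,x}$. It shows that data of bounded charge with $\|e^{it\Delta}u_0\|_{L^4(t\ge0)}$ small give solutions that are global forward and scatter. The nonlinearity is a sum of multilinear forms, and the same argument with one derivative gives a smooth flow on $H^1$. Solutions and their variations lie in $L^4_{t,\mathrm{loc}}W^{1,4}$, and a solution continues while $\|\rd_ru\|$ is bounded.

Fix $0<\varsigma<\min\{s-1,\frac12\}$. By Hardy's inequality, $u\mapsto A_\theta u/r$ is a bounded cubic map on $H^1$, and $W\in L^1_{t,\mathrm{loc}}(L^\infty\cap\dot W^{1,4})\subset L^1_{t,\mathrm{loc}}C^{1/2}$. Thus \eqref{eq:conj} propagates Sobolev regularity of any order less than $\frac12$. By interpolation, $v(t)\in H^\varsigma$ depends continuously on $u_0\in H^s$.

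\subsection{Modulation parameters}
Fix a nonzero $\phi\in C_c^\infty(0,1)$ with $\phi\ge0$, and put $\phi_\la=\phi(\cdot/\la)$. Let
\[
\|f\|_\cH=\|\rd_rf\|+\Big\|\frac f{\la+r}\Big\|,\qquad\|f\|_*=\int_0^\infty|f|\frac{\la\,dr}{\la+r}.
\]

\begin{prop}[{Decomposition \cite[Section~4]{KKO2}}]\label{prop:dec}
If $\|u\|,\|v\|\le M$ and $\|\rd_ru\|$ is large in terms of $M$, then
\[
u=Q_\zeta+z,\qquad\int z\phi_\la=0,\qquad\|z\|_\cH\ls1,\qquad\la=|\zeta|\sim\|\rd_ru\|^{-1}.
\]
This is the only decomposition with $\int z\phi_\la=0$ and $\la\|z\|_\cH$ small.
\end{prop}

By the implicit function theorem, $\zeta$ is a smooth function of $u$. \textbf{Until the end of Section~\ref{sec:5}, we consider $H^1$ solutions with $\|u\|,\|v\|\le M$, on time intervals $[0,t]\subset[0,1]$ on which $\la$ is sufficiently small in terms of $M$.} Define
\[
h=\frac r{\la^2+r^2},\qquad q=\frac{2\la^2}{\la^2+r^2},\qquad H_\la=-\Delta_1-|Q_\zeta|^2.
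\]
Then $H_\la h=0$, $r\rd_rh=(q-1)h$, $\la\rd_\la h=-qh$ and $\int qh^2=\frac12$. The identities $L_Q^*(\frac r2Q)=Q$ and $L_Q^*(i\frac r2Q)=-i\Lambda Q$ become
\begin{equation}\label{eq:gk}
-iL_{Q_\zeta}^*(\sqrt2\,i\,ch)=dQ_\zeta[c],\qquad c\in\C.
\end{equation}
Let $\nu[f]=2\int fqh$, $f^\perp=f-\nu[f]h$ and $\nu=\nu[v]$. Note that $|\nu[f]|\ls\min\{\|f\|,\|f\|_*\}$. Equation \eqref{eq:conj} is now $i\rd_tv=(H_\la+U)v$, with the real potential $U=U_1+U_2$,
\[
U_1=-2\Re(\bar Q_\zeta z)+\mathcal I\Re(\bar Q_\zeta u_1),\qquad U_2=-|z|^2+\mathcal I\Re(\bar zu_1).
\]

We write $\delta$ for the derivative with respect to the data in a fixed direction of $H^1$, at fixed $(t,r)$. Set
\[
G=\|\delta u\|+\|\delta v\|,\quad\kappa=|\delta\zeta|/\la,\quad n=\|v^\perp\|_*+\la^{1/2},\quad n_\delta=\|\delta(v^\perp)\|_*+nG.
\]
Varying the orthogonality condition gives $\kappa\ls\|\delta u\|$. Hence $|\delta\nu|\ls G$. Also $\|v\|_*\ls1+n$ and $\|\delta v\|_*\ls|\delta\nu|+\kappa+n_\delta$.

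\begin{lem}\label{lem:inv}
Let $\mathcal Lf=\D_uf+\frac{u_a}r\int_0^r\Re(\bar u_bf)r'dr'$, where $u_a,u_b$ lie on the segment joining $Q_\zeta$ to $u$. For $f\in H^1$ and $c=\la^{-2}|\int f\phi_\la|$,
\[
\|f\|_\cH\ls\|\mathcal Lf\|+c,\qquad|f(r)|\ls(1+r/\la)(\|\mathcal Lf\|_*+c).
\]
\end{lem}

\begin{proof}
Rescale to $\zeta=1$, so that $\|z\|_\cH$ is small. On $\{r<2\}$, $L_Q$ is a compact perturbation of $\rd_r$, both from $H^1$ to $L^2$ and from $W^{1,1}(dr)$ to $L^1(dr)$. By uniqueness for Volterra equations, its kernel is spanned by $\Lambda Q$ and $iQ$, and $f\mapsto\int f\phi$ is injective on this kernel. As $\mathcal L-L_Q$ is small in both operator norms, both estimates hold on $\{r\le2\}$.

For $r\ge2$ we have $A_\theta\le-1$. So $\Phi=r|f|+\int_0^r|u_bf|r'dr'$ satisfies $\Phi'\le r|\mathcal Lf|+(|u_a|+|u_b|)\Phi$. By Cauchy--Schwarz, the integral of $|u_a|+|u_b|$ over $[r',r]$ is at most $\frac12\log(r/r')+C$. Gronwall's inequality gives
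\[
\frac{\Phi(r)}r\ls r^{-1/2}\Big(\Phi(2)+\int_2^r(r')^{1/2}|\mathcal Lf|dr'\Big).
\]
This proves the pointwise bound. By Hardy's inequality it bounds $\|f/r\|_{L^2(r\ge2)}$, and by Cauchy--Schwarz it bounds $\sup\Phi/r$. The equation then bounds $\|\rd_rf\|$.
\end{proof}

\begin{lem}[Fixed-time estimates]\label{lem:fix}
We have $\|\delta z\|_\cH\ls\|\delta v\|+\kappa$ and
\begin{gather}
\begin{aligned}
|U_1|&\ls\frac{(1+n)\la^{1/2}}{(\la+r)^{3/2}},&|U_2|&\ls\frac{(1+n)^2}{1+r},\\
|\delta U_1|&\ls\frac{(G+n_\delta)\la^{1/2}}{(\la+r)^{3/2}},\quad&|\delta U_2|&\ls\frac{(1+n)(G+n_\delta)}{1+r},
\end{aligned}\label{eq:U}\\
\|\delta U\|_{L^\infty}\ls\la^{-1}(1+n)(|\delta\nu|+\kappa+n_\delta),\label{eq:dU}\\
|\zeta'|\ls1,\qquad|\zeta'-\nu|\ls n,\qquad|\delta\zeta'|\ls G,\qquad|\delta\zeta'-\delta\nu|\ls n_\delta.\label{eq:mod}
\end{gather}
Moreover, $S\coloneqq-2\int vh\,(iU+q\la'/\la)$ satisfies
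\begin{equation}\label{eq:S}
\Big|S+\frac{|\nu|^2}{\bar\zeta}\Big|\ls\frac{(1+n)n}\la,\qquad\Big|\delta\Big(S+\frac{|\nu|^2}{\bar\zeta}\Big)\Big|\ls\frac{(1+n)n_\delta}\la.
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1:} \emph{Bounds for $z$.} Let $\tilde A=A_\theta[u]-A_\theta[Q_\zeta]$. From $\|z\|_\cH+\|z\|\ls1$ we get $|\tilde A|/r\ls(1+r)^{-1}$, and $|z|\ls(1+r)^{-1/2}$ for $r\ge\la$. We have $u_1=\mathcal Lz$ with $u_a=Q_\zeta$ and $u_b=\frac12(u+Q_\zeta)$. Also
\[
L_u\delta z=\delta u_1-(L_u-L_{Q_\zeta})\delta Q_\zeta,\qquad|(L_u-L_{Q_\zeta})\delta Q_\zeta|\ls\kappa\Big(|Q_\zeta|+\frac{|z|}{\la+r}\Big),
\]
and $|\int\delta z\,\phi_\la|\ls\kappa\la^2$. The error term is $O(\kappa)$ in $\|\cdot\|$ and in $\|\cdot\|_*$. Lemma~\ref{lem:inv} gives the bound on $\|\delta z\|_\cH$. Using $\|\delta z\|\ls G$, it also gives $|\delta\tilde A|/r\ls G(1+r)^{-1}$ and
\[
|z|\ls\frac{1+n}{(1+r)^{1/2}},\qquad|\delta z|\ls\min\Big\{\frac{G+n_\delta}{(1+r)^{1/2}},\ \Big(1+\frac r\la\Big)(|\delta\nu|+\kappa+n_\delta)\Big\}.
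\]

\textbf{Step 2:} \emph{The potential.} Since $\min\{1,r'/r\}(\la+r')^{-1}\ls(\la+r+r')^{-1}$,
\[
\mathcal I|Q_\zeta f|\ls\min\big\{\la^{-1}\|f\|_*,\ \la^{1/2}(\la+r)^{-3/2}(\|f\|_*+\|f\|)\big\}.
\]
Further, $\mathcal I|gf|\ls\min\{\|g\|_{L^\infty}\|f\|_*+\|g\|_\cH\|f\|,\ r^{-1}\|g\|\|f\|\}$. These bounds and Step~1 prove \eqref{eq:U} and \eqref{eq:dU}.

\textbf{Step 3:} \emph{The parameter.} Differentiate the orthogonality condition in time and use \eqref{eq:gk}:
\[
\int dQ_\zeta[\zeta'-\nu]\phi_\la=-i\int L_{Q_\zeta}^*(\sqrt2\,iv^\perp)\phi_\la-i\int\big((L_u^*-L_{Q_\zeta}^*)u_1\big)\phi_\la+\int z\,\rd_t\phi_\la.
\]
The left side has size $\sim|\zeta'-\nu|$. The terms on the right are $O(\min\{1,\|v^\perp\|_*\})$, $O(\la)$ and $O(\la|\zeta'|)$. This gives the first two bounds in \eqref{eq:mod}. For the others, apply $\delta$ to the identity. The coefficients depend on $\zeta$ by scaling and phase, so varying one costs a factor $\kappa$. Varying $z$, $v$ or $\tilde A$ costs a factor $G$, and varying $v^\perp$ replaces $\min\{1,n\}$ by $\min\{G,n_\delta\}$.

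\textbf{Step 4:} \emph{The term $S$.} We have $S=-\nu\la'/\la-2i\int vhU$. By \eqref{eq:conj},
\[
U=V+\frac{2(q-1)\tilde A}{r^2}+\frac{\rd_r\tilde A}r+\frac{\tilde A^2}{r^2}.
\]
The two middle terms contribute $\int_0^\infty\rd_r(h^2\tilde A)dr=0$ to $\int h^2U$. Write $V=V_0+V_1+V_2$ according to $\bar uv=\bar Q_\zeta\nu h+\bar Q_\zeta v^\perp+\bar zv$. Direct integration gives $V_0=-q\Im(\nu/\zeta)$. Hence
\[
\int vhU=-\frac\nu2\Im\frac\nu\zeta+\nu\int h^2V_1+\int v^\perp hU_1+\int vhU_2+\nu\int h^2\Big(V_2-U_2+\frac{\tilde A^2}{r^2}\Big).
\]
The second and third terms are $O((1+n)n/\la)$. Since $V_2$ obeys the same bounds as $U_2$, the last two are $O((1+n)^2\Lg)$, which is smaller because $n\ge\la^{1/2}$. Finally $\la'/\la=\Re(\nu/\zeta)+O(n/\la)$, so the main part of $S$ is $-\nu\,\overline{\nu/\zeta}$. Varying each error term and using \eqref{eq:U} and \eqref{eq:mod} gives the second bound in \eqref{eq:S}.
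\end{proof}

\section{Local decay and the linearized flow}\label{sec:3}

After conjugation by $r^{1/2}$, $H_1$ is the operator $-\rd_r^2+\frac3{4r^2}-\frac8{(1+r^2)^2}$ of \cite{KST}. We quote the following facts, in which $\la=1$.

\begin{prop}[{\cite[Sections~4--5]{KST}}]\label{prop:KST}
The spectrum of $H_1$ is $[0,\infty)$ and is absolutely continuous. There are generalized eigenfunctions $H_1\varphi=\xi\varphi$ such that $f\mapsto\hat f(\xi)=\int f\varphi(\cdot,\xi)$ is unitary onto $L^2(\varrho\,d\xi)$, where $\varrho\sim(\xi\log^2\xi)^{-1}$ for $\xi\le\frac12$ and $\varrho\sim\xi$ for $\xi\ge\frac12$. They satisfy
\[
|\varphi-h|\ls\xi r\log(1+r^2)\quad(r^2\xi\le1),\qquad\varphi^2\varrho\ls(r^2\xi)^{-1/2}\quad(r^2\xi\ge1).
\]
If $\cK$ is defined by $\widehat{\Lambda f}=-2\xi\rd_\xi\hat f+\widehat{\cK f}$, then $\cK$ and its commutator with $\xi\rd_\xi$ are bounded on $L^2$.
\end{prop}

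Let $\cK_\la$ be the conjugate of $\cK$ by scaling, and put $\dot H=\la\rd_\la H_\la=O(\la^2(\la+r)^{-4})$. At $\la=1$ we have $\dot H=-2H_1-[\Lambda,H_1]$ and $\la\rd_\la\cK_\la=-[\Lambda,\cK]$. Therefore
\begin{equation}\label{eq:K}
[H_\la,\cK_\la]=\dot H,\qquad\|\cK_\la\|_{L^2\to L^2}+\|\la\rd_\la\cK_\la\|_{L^2\to L^2}\ls1.
\end{equation}

\begin{lem}[Local decay]\label{lem:decay}
Let $I$ be a time interval and $\la_I=\max_I\la$. If $|I|\gtrsim\la_I^2$, then $\|n\|_I\ls1$. If $|I|\gtrsim\la_I^{3/2}$, then
\[
\|n\|_I\ls\la_I^{1/10},\qquad\|n_\delta\|_I\ls\la_I^{1/10}\sup_IG.
\]
\end{lem}

\begin{proof}
By subdivision, it suffices to treat intervals $J=[t_1,t_2]$ with $|J|\ls\la^{3/2}$. On these, $\la\sim\la_1$ by \eqref{eq:mod}.

\textbf{Step 1:} \emph{A linear estimate.} Let $\cN_J(f)=\|f\|_{L^\infty_JL^2}+\|(i\rd_t-H_{\la(t)})f\|_{L^1_JL^2}$. We claim that
\begin{equation}\label{eq:lin}
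\sup_r\|f^\perp(\cdot,r)\|_{L^2(J)}\ls\cN_J(f),\quad\big\|\|f^\perp\|_*\big\|_{L^2(J)}\ls\la\log\Big(2+\frac{|J|}{\la^2}\Big)\cN_J(f).
\end{equation}
We may freeze the operator at $\la_1$, since $\|H_{\la(t)}-H_{\la_1}\|_{L^1_JL^\infty}\ls|J|^2\la^{-3}\ls1$. Proposition~\ref{prop:KST} gives $|\varphi-\mathbf 1_{\xi\le1/2}h|^2\varrho\ls1$ for all $r$ and $\xi$. Let $c(t)=\int_0^{1/2}\hat f\varrho\,d\xi$, computed at scale $\la_1$, so that $|c|\ls\|f\|$. Plancherel's theorem in time and Duhamel's formula give $\sup_r\|f-ch(t_1)\|_{L^2(J)}\ls\cN_J(f)$. The map $f\mapsto f^\perp$ is bounded in this norm, and $\|(h(t_1))^\perp\|_{L^2(J)}\ls|J|^{3/2}\la^{-2}\ls1$. This proves the first bound. For the second, use the first on $r\le\la+|J|^{1/2}$ and Cauchy--Schwarz outside.

\textbf{Step 2:} \emph{The solution.} By \eqref{eq:U}, $\cN_J(v)\ls1+\la^{-1/4}\|n\|_{L^2(J)}+\|n\|_{L^2(J)}^2$. These norms are finite by the local theory. With \eqref{eq:lin} and continuity in $t_2$, we get $\cN_J(v)\ls1$. The bounds on $n$ follow. We also get $\|n_0\|_{L^2(J)}\ls\la\Lg$ for $n_0=\|v^\perp\|_*+\la^2\|\dot Hv^\perp\|$.

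\textbf{Step 3:} \emph{The variation.} Let $|J|\sim\la^{3/2}$ and $\sup_JG=1$. Put $\varkappa=\delta\la/\la$ and $f=\delta v+\varkappa\nu qh$. Then $\delta(v^\perp)=f-(\delta\nu)h$. Varying $\nu[v^\perp]=0$ gives $n_\delta\ls\|f^\perp\|_*+n$. Since $H_\la(qh)=\dot Hh$,
\[
(i\rd_t-H_\la)f=U\delta v+(\delta U)v+\varkappa\dot Hv^\perp+i\rd_t(\varkappa\nu qh).
\]
Here $|\varkappa'|\ls\la^{-1}$. As $\int vH_\la(qh)=\int v^\perp\dot Hh$, we also have $|\nu'|\ls\la^{-2}n_0+\|U\|_{L^\infty}+\la^{-1}$. On a subinterval $J'$ of length $\sim\la^{7/4}$, we obtain from \eqref{eq:dU} and \eqref{eq:lin}
\[
\cN_{J'}(f)\ls1+\la^{7/8}\Lg\,\cN_{J'}(f)+\la^{-9/8}\|n_0\|_{L^2(J')}.
\]
Absorb the middle term and sum the squares over the $O(\la^{-1/4})$ subintervals. This gives $\sum\cN_{J'}(f)^2\ls\la^{-1/4}\Lg^2$. By \eqref{eq:lin}, $\|n_\delta\|_J\ls\la^{1/8}\Lg^2$.
\end{proof}

\begin{lem}[Energy estimate for the variation]\label{lem:en}
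For $t_0\le t$,
\[
G(t)\ls G(t_0)+\int_{t_0}^t\la^{-1}(1+n)(|\delta\nu|+\kappa+n_\delta)\,dt'.
\]
\end{lem}

\begin{proof}
Let $g=\delta v+\varkappa\cK_\la v$. By \eqref{eq:K}, the large term $\varkappa\dot Hv$ cancels:
\[
(i\rd_t-H_\la-U)g=(\delta U)v+\varkappa[\cK_\la,U]v+i\big(\rd_t(\varkappa\cK_\la)\big)v.
\]
By Lemma~\ref{lem:fix}, the derivatives of $\|g\|$ and $\kappa$ are bounded by the integrand. On $r\ge1$, the variation of the real potential in \eqref{CSS} is $O(G)$ in $L^\infty$, and $\delta u$ is $O(G)$ in $H^1$. So the derivative of $\|(1-\chi)\delta u\|$ is $O(G)=O(\la^{-1/2}n_\delta)$. Finally, the bound on $\|\delta z\|_\cH$ shows that $G\sim\|g\|+\kappa+\|(1-\chi)\delta u\|$.
\end{proof}

\section{The modulation law}\label{sec:4}

For $\Im w<0$ define
\[
\cP(t,w)=2\int vh\,\m,\qquad\m=\exp\frac{ir^2}{4(w-t)},\qquad F(w)=\cP(0,w).
\]
Note that $|\m|\le1$, and that $|\cP(t,t-i\tau)|\ls\Lg^{1/2}$ for $\tau\le1$. If $\sigma\sim\la^{19/10}$, then
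\begin{equation}\label{eq:diag}
\cP(t,t-i\sigma)=\nu\,\Gamma(\sigma/\la^2)+O(\la^{-1/20}n),\qquad\Gamma(x)=\int_0^\infty\frac{2y^3e^{-y^2/4x}}{(1+y^2)^2}dy.
\end{equation}
The variation of the error is $O(\la^{-1/20}n_\delta)$. For large $x$, $\Gamma=\log x+O(1)$ and $x\Gamma'=1+O(x^{-1/2})$. Together with Lemma~\ref{lem:decay}, \eqref{eq:diag} gives the a priori bound
\begin{equation}\label{eq:ap}
\|\nu\|_I\ls|\log\la_I|^{-1/2}\qquad\text{if }|I|\gtrsim\la_I.
\end{equation}

\begin{prop}[Modulation law]\label{prop:law}
For $t_1\le t\le\Re w$ and $\la(t)^2\le|w-t|\le1$,
\begin{equation}\label{eq:law}
\cP(t,w)=\cP(t_1,w)+\int_{t_1}^t\Big(S(t')-\frac{\nu(t')}{w-t'}\Big)dt'+O\Big(\frac{\la(t)}{|w-t|^{1/2}}+|w-t_1|^{1/2}\Big).
\end{equation}
\end{prop}

\begin{proof}
We have $H_\la(h\m)=-h\big(\m_{rr}+\frac{2q-1}r\m_r\big)$ and $\m_t+i(\m_{rr}-\frac1r\m_r)=0$. Therefore
\[
\rd_t\cP=S-\frac\nu{w-t}+\cR,\qquad\cR(t,w)=-2\int vh(\m-1)\Big(\frac q{w-t}+iU+\frac{q\la'}\la\Big).
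\]
Let $\theta=|w-t|$. Use $rh\le1$, $|\m-1|\ls\min\{1,r^2/\theta\}$, \eqref{eq:U} and Cauchy--Schwarz:
\begin{equation}\label{eq:R}
|\cR|\ls\frac\la{\theta^{3/2}}+\frac{(1+n)^2}{\theta^{1/2}},\qquad|\delta\cR|\ls\frac{\la G}{\theta^{3/2}}+\frac{(1+n)(G+n_\delta)}{\theta^{1/2}}.
\end{equation}
Now integrate over dyadic ranges of $|w-t'|$, using $\la(t')\ls\la(t)+t-t'$ and the first assertion of Lemma~\ref{lem:decay}.
\end{proof}

\begin{rem}
The coefficients in the law can be checked on the explicit pseudoconformal solution, although its energy is infinite. There $\zeta=t$ and $v=he^{ir^2/4t}$. So $\cP\approx\log\frac{w-t}{wt}+\mathrm{const}$, whose time derivative is $-\frac1t-\frac1{w-t}$, as \eqref{eq:S} and \eqref{eq:law} predict.
\end{rem}

We next describe $F$. As a function of $1/w$, it is the Fourier--Laplace transform of $4vh$ in the variable $r^2/4$. By Plancherel's theorem and conformal invariance, $\iint_{\Im w<0}|F'|^2\ls\|rhv(0)\|^2$. By the Paley--Wiener theorem, $F'(w)=\int_0^\infty\Theta(\xi)e^{-i\xi w}d\xi$ with $\int|\Theta|^2d\xi/\xi\ls\|rhv(0)\|^2$. Put
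\[
a(\tau)^2=\int_0^\infty|\Theta|^2\min\Big\{\xi\tau,\frac1{\xi\tau}\Big\}\frac{d\xi}\xi,\qquad\fe(\tau)=a(\tau)+|\log\tau|^{-1/2}.
\]
Then $a(2\tau)\sim a(\tau)$ and $\sup a^2+\int_0^\infty a^2d\tau/\tau\ls\|v\|^2$. Also $a(\tau)\to0$ as $\tau\to0$, and $a$ depends continuously on $u(0)\in H^1$, uniformly in $\tau$. Split at $\xi=1/\tau$, and use Cauchy--Schwarz and, for the high frequencies, Plancherel's theorem. For $I=[t_1,t_1+\tau]$ and $0<\sigma\le\tau$ this gives
\begin{equation}\label{eq:Fosc}
\tau|F'(t_1-i\tau)|+\|F(\cdot-i\sigma)-F(t_1-i\tau)\|_I\ls a(\tau).
\end{equation}

\begin{lem}\label{lem:F}
For $0<|w|\le2$ and $\Im w\le0$,
\[
\Big|\int fh\,e^{ir^2/4w}\Big|\ls\Lg^{1/2}\|f\|+\la^\varsigma\|f\|_{H^\varsigma},
\]
and the integral is continuous in $w$ on this set.
\end{lem}

\begin{proof}
Use Cauchy--Schwarz for $r\ls1/\la$. A smooth dyadic piece of $he^{ir^2/4w}$ at $r\sim R\gtrsim1/\la$ is $O(1)$ in $L^2$. By one integration by parts it is $O(1/R)$ in $H^{-1}$. So it is $O(R^{-\varsigma})$ in $H^{-\varsigma}$, and the dyadic sum converges uniformly.
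\end{proof}

\begin{lem}[Influence of the past]\label{lem:past}
Let $\la_1\ls\tau\le\la_1^{1/2}$. If $\Re w_j\ge t_1$ and $|w_j-t_1|\sim\tau$, then
\begin{equation}\label{eq:past1}
\cP(t_1,w_1)-\cP(t_1,w_2)=F(w_1)-F(w_2)+O(|\log\tau|^{-1/2}).
\end{equation}
With $\sigma=\la_1^{19/10}$ and $I=[t_1,t_1+\tau]$,
\begin{equation}\label{eq:past2}
\|\cP(t_1,\cdot-i\sigma)-\cP(t_1,t_1-i\tau)\|_I\ls\fe(\tau).
\end{equation}
\end{lem}

\begin{proof}
Integrate the formula for $\rd_t\cP$ over $[0,t_1]$ and subtract its values at the two points $w$. The term $S$ drops out. For $t_1-t'\gg\tau$, the two functions $\m$ differ by $O(\min\{1,r^2\tau/\theta^2\})$, so the bound \eqref{eq:R} for the difference improves by a factor $(\tau/\theta)^{1/4}$. Thus $\cR$ contributes $O(\tau^{1/4}+\la_1^{1/20})$ in all.

On $t_1-t'\ge\tau$, the kernels $1/(w-t')$ differ by $O(\tau/(t_1-t')^2)$. This range contributes $O(|\log\tau|^{-1/2})$, by \eqref{eq:ap} on dyadic intervals. The range $t_1-t'\le\tau$ contributes the same, by Cauchy--Schwarz for \eqref{eq:past1} and by Hilbert's inequality for \eqref{eq:past2}. In \eqref{eq:past2}, the term $F$ is bounded by \eqref{eq:Fosc}.
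\end{proof}

\begin{prop}[Motion on one scale]\label{prop:step}
Let $I=[t_1,t_2]$, with $\la_1\ls|I|\le\tau\ls\la_1\Lg_1$, and suppose that $\frac12\la_1\le\la\le2\la_1$ on $I$. Put $\hn=\cP(t_1,t_1-i\tau)/\log(\tau/\la_1^2)$. Then
\[
\tau^{-1/2}\big(\|\nu-\hn\|_{L^2(I)}+\|\zeta'-\hn\|_{L^2(I)}\big)\ls\frac{\fe(\tau)}{\Lg_1}\Big(1+\frac{\tau|\hn|}{\la_1}\Big).
\]
\end{prop}

\begin{proof}
Let $\sigma=\la_1^{19/10}$, and write $[f]=\tau^{-1/2}\|f\|_{L^2(I)}$. Define
\begin{equation}\label{eq:A}
\cA f(t)=f(t)\log\frac\sigma{\la_1^2}+\int_{t_1}^t\frac{f(t')\,dt'}{t-t'+\sigma}.
\end{equation}
The function $(|t|+\sigma)^{-1}=\int_0^\infty e^{-x\sigma}e^{-x|t|}dx$ is positive definite. Pairing with $f$ therefore gives $[\cA f]\ge\frac1{10}\Lg_1[f]$. Moreover $\cA1=\log((t-t_1+\sigma)/\la_1^2)$, so $[\cA1-\log(\tau/\la_1^2)]\ls1$.

Take $w=t-i\sigma$ in \eqref{eq:law}, and use \eqref{eq:diag} and \eqref{eq:S}. The kernels $(t-i\sigma)^{-1}$ and $(t+\sigma)^{-1}$ differ by $O(1)$ in $L^1(0,\infty)$. By Lemma~\ref{lem:decay},
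\[
[\cA\nu-\cP(t_1,\cdot-i\sigma)]\ls[\nu]+\frac\tau{\la_1}[\nu]^2+\la_1^{1/30}.
\]
Since $[\nu]+|\hn|\ls\Lg_1^{-1/2}$, \eqref{eq:past2} now gives
\[
\Lg_1[\nu-\hn]\ls\fe(\tau)+\frac\tau{\la_1}\Lg_1^{-1/2}\big(|\hn|+[\nu-\hn]\big).
\]
The last term is absorbed because $\tau/\la_1\ls\Lg_1$. The bound for $\zeta'$ follows from \eqref{eq:mod}.
\end{proof}

\section{Incoming solutions}\label{sec:5}

Let $\mu>0$ be small in terms of $M$, and let $|\ell|\ge1/M$ and $t_0\in[0,\frac12]$. Put $\tau_0=\la_0\Lg_0/(10|\ell|)$ and $w_0=t_0-i\tau_0$. We say that $u$ is \emph{$(\ell,\mu)$-incoming at $t_0$}, with weight $\omega(w)\ge0$, if:
\begin{enumerate}
\item[(I1)] $|\cP(t_0,w_0)+\ell|\le\mu|\ell|$ and $\Re(\zeta_0/\ell)>0$;
\item[(I2)] $\Lg_0\ge\mu^{-4}$, and $a(\tau)\le\mu$ for $\tau\le\la_0^{1/2}$;
\item[(I3)] $|F(w)-F(w_0)+\ell\omega(w)|\le\mu$ when $\Re w\ge t_0$ and $\tau_0\le|w-t_0|\le\tau_0\Lg_0^6$.
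\end{enumerate}
The weight is nonzero only in the proof of Theorem~\ref{thm:3}. Starting from $p_{-1}=-\ell$, define
\begin{gather*}
\tau_k=\frac{\la_k\Lg_k}{10|p_{k-1}|},\qquad t_{k+1}=t_k+\tau_k,\qquad I_k=[t_k,t_{k+1}],\qquad w_k=t_k-i\tau_k,\\
p_k=\cP(t_k,w_k),\qquad\hn_k=\frac{p_k}{\log(\tau_k/\la_k^2)},\qquad d_k=\frac{\fe(\tau_k)}{\Lg_k}.
\end{gather*}
Let $k_*\in[1,\infty]$ be the first index with $\Re(\zeta_k/\ell)\le0$.

\subsection{Collapse or rotation}

\begin{prop}\label{prop:pass}
Let $u$ be $(\ell,\mu)$-incoming at $t_0$.
\begin{enumerate}
\item The solution exists on $I_k$ for all $k\le k_*$, and $p_k=-\ell(1+\omega(w_k)+O(\mu))$.
\item If $k_*=\infty$, then $u$ blows up at $T=\lim t_k$, with $T-t_k\sim\tau_k$. The sequence $p_k-F(w_k)$ converges, and $\zeta(t)=-(1+o(1))p_k\frac{T-t}{|\log(T-t)|}$ on $I_k$.
\item If $\omega=0$, there is $\T\in\C$ such that
\begin{equation}\label{eq:line}
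\zeta(t)\Lg(t)=(1+O(\mu))\,\ell\,(\T-t).
\end{equation}
If $k_*=\infty$, then $\T=T$ and \eqref{eq:line} holds on $[t_0,T)$. Otherwise $\Im\T\neq0$, the solution exists until $\la$ reaches $\la_0\Lg_0^5$, and \eqref{eq:line} holds from $t_0$ until then.
\end{enumerate}
\end{prop}

\begin{proof}
By phase rotation, assume $p\coloneqq-\ell>0$. We argue by induction on $k$, under the hypothesis
\begin{equation}\label{eq:boot}
|p_j-p(1+\omega(w_j))|\le p/200\qquad(0\le j<k).
\end{equation}
We take $k\le k_*$, except that for $\omega=0$ we continue while $\la_k\le\la_0\Lg_0^5$.

\textbf{Step 1:} \emph{One step.} Since $1\ls|p_{k-1}|\ls\Lg_k^{1/2}$, we have $\la_k\ls\tau_k\ls\la_k\Lg_k$. For $k\ge1$, the previous step gives $\tau_k\sim\tau_{k-1}$. By \eqref{eq:law} on $I_{k-1}$, \eqref{eq:past1} and \eqref{eq:Fosc},
\begin{equation}\label{eq:inc}
|p_k-p_{k-1}|\ls\fe(\tau_k),\qquad|\hn_k-\hn_{k-1}|\ls d_k.
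\end{equation}
Using this, or (I1) for $k=0$, we get $\tau_k|\hn_k|=\frac1{10}\la_k(1+O(\mu))$. By Proposition~\ref{prop:step} and continuity, $\la$ stays in $[\frac12\la_k,2\la_k]$ on $I_k$, and
\begin{equation}\label{eq:one}
\|\nu-\hn_k\|_{I_k}+\|\zeta'-\hn_k\|_{I_k}\ls d_k,\qquad\zeta(t)=\zeta_k+\hn_k(t-t_k)+O(\mu\la_k).
\end{equation}
In particular $|\zeta_{k+1}-\zeta_k-\frac1{10}\la_k|\le\frac1{500}\la_k$.

\textbf{Step 2:} \emph{Summation.} So $\Re\zeta$ increases by about $\la_j/10$ on each $I_j$. Hence the sum of the $\la_i$, over the indices $i$ between $j$ and $k_*$, is at most an absolute constant times $\la_j$. This forces geometric decay towards $k_*$. Since $\tau_j/\la_j$ changes by a factor $1+O(\mu)$ at each step, there is an absolute $c>0$ with
\begin{equation}\label{eq:geo}
\la_i/\la_j+\tau_i/\tau_j\ls e^{-2c|i-j|}\qquad\text{for }i\text{ between }j\text{ and }k_*.
\end{equation}
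Each dyadic range thus contains boundedly many $\tau_j$, and $\sum a(\tau_j)^2\ls1$. Put $\tilde d_j=\sum_ie^{-c|i-j|}d_i$. By Cauchy--Schwarz,
\begin{equation}\label{eq:sum}
\sum_{i\le j\le k_*}\tilde d_j\ls\Lg_i^{-1/2},\qquad\sum_j\tilde d_j\ls\Lg_0^{-1/2}.
\end{equation}
Let $m=\min\{k,k_*\}$. Integrate $\zeta'$ from $t_m$ and use \eqref{eq:inc}--\eqref{eq:geo}:
\begin{equation}\label{eq:str}
\zeta(t)=\hn_j(t-t_m)+O(\la_m+\tau_j\tilde d_j),\qquad|t-w_m|\sim\tau_j\qquad(t\in I_j).
\end{equation}
By \eqref{eq:S} and \eqref{eq:one}, replacing $S$ by $-|\hn_j|^2/\bar\zeta$ and $\nu$ by $\hn_j$ in the following integral costs $O(d_j)$. Then \eqref{eq:str} gives the main cancellation
\begin{equation}\label{eq:canc}
\int_{I_j}\Big|S-\frac\nu{w_m-t}\Big|dt\ls\tilde d_j+\Lg_j^{-1/2}e^{-c|j-m|}.
\end{equation}

\textbf{Step 3:} \emph{The case $k\le k_*$.} Apply \eqref{eq:law} on $[t_i,t_k]$ with $w=w_k$. By \eqref{eq:canc} and \eqref{eq:sum}, $p_k=\cP(t_i,w_k)+O(\Lg_i^{-1/2})$. As $|w_k-t_i|\sim\tau_i$, \eqref{eq:past1} yields
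\[
p_k-F(w_k)=p_i-F(w_i)+O(\Lg_i^{-1/2}),\qquad i\le k\le k_*.
\]
With $i=0$, (I1) and (I3), this improves \eqref{eq:boot} and proves (1). If $k_*=\infty$, it shows that $p_k-F(w_k)$ converges. The rest of (2) follows from \eqref{eq:geo} and from \eqref{eq:str} with $m\to\infty$, since $\tilde d_j=o(1/\Lg_j)$.

\textbf{Step 4:} \emph{The case $\omega=0$ and $k>k_*=m$.} Using \eqref{eq:past1} $O(\log\Lg_0)$ times and (I3), we get $\cP(t_0,w_k)=p+O(\mu p)$. By \eqref{eq:law} and \eqref{eq:canc},
\[
p_k=p+\int_{t_0}^{t_k}\nu(t)\Big(\frac1{w_m-t}-\frac1{w_k-t}\Big)dt+O(\mu p).
\]
Let $x=t_k-t_m\sim\tau_k$. For $t<t_m-x$ the bracket is $O(x/(t_m-t)^2)$. For $|t-t_m|\le x$ its second term is $O(1/x)$. Up to $O(\Lg_0^{-1/2})$, the integral is therefore that of $\nu/(t_m-t)$ over $\{\tau_m\le|t-t_m|\le x,\ t\ge t_0\}$.

Set $p(t)=p_j$ on $I_j$, and $p(t)=p$ for $t<t_0$. Replacing $\nu$ by $p(t)/|\log|t-t_m||$ costs $\sum_j(d_j+p\Lg_j^{-2}\log\Lg_j)\ls\mu p$. Including the times $t<t_0$ costs $O(p\Lg_0^{-1}\log\Lg_0)$, since $x\le\tau_0\Lg_0^6$. Hence
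\[
p(t_m+x)=p-D(x)+O(\mu p),\qquad D(x)=\int_{\tau_m}^x\frac{p(t_m+y)-p(t_m-y)}{y|\log y|}dy.
\]
This holds at all earlier grid points too. It holds between them because $D$ changes by $O(p/\Lg_0)$ in one step. By Step~3, $p(t_m-x)=p+O(\mu p)$. Thus
\[
x|\log x|\,D'=-D+O(\mu p),\qquad D(\tau_m)=0.
\]
The sign is favorable, so $|D|\ls\mu p$. Therefore $p_k=p(1+O(\mu))$, which closes the induction.

\textbf{Step 5:} \emph{Proof of \eqref{eq:line}.} By \eqref{eq:one}, $\zeta\Lg-\zeta_j\Lg_j=p(t-t_j)+O(\mu p\tau_j)$ on $I_j$. If $k_*=\infty$, sum these increments up to $T$. Otherwise sum them from $t_m$, where $m=k_*$, and set $\T=t_m-\zeta_m\Lg_m/p$. Since $|\Re\zeta_m|\le\la_m/5$, we have $|\Im\T|\sim\tau_m$, and $|\T-t|\sim\tau_j$ on $I_j$. This proves (3).
\end{proof}

\begin{rem}\label{rem:T}
Suppose that \eqref{eq:line} holds with $(\ell,\T)$ and with $(\ell',\T')$, where $\ell'/\ell=1+O(\mu)$. Evaluating at $t=\Re\T$ gives $|\T'-\T|\ls\mu|\Im\T|$. So the sign of $\Im\T$ is unambiguous. By the same comparison and continuous dependence, each condition $\pm\Im\T>0$ is open among incoming solutions. Evaluating at a fixed time close to a blow-up time shows that $\T$ is continuous at blow-up data.
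\end{rem}

\subsection{The linearized flow}
Let $Z=\Lg\,\delta\zeta$ and $\sigma_k=\la_k^{19/10}$. The numbers $t_k,\tau_k,\sigma_k$ are not varied. Put
\[
\beta_k=\tau_k\|\delta\cP(t_0,\cdot-i\sigma_k)\|_{I_k},\qquad N=\tau_0G(t_0)+\sum_{k<k_*}\beta_k.
\]
By Cauchy--Schwarz, $\beta_k\ls\tau_k\Lg_k^{1/2}G(t_0)$.

\begin{prop}\label{prop:Z}
Let $u$ be $(\ell,\mu)$-incoming at $t_0$, with $\omega=0$ and $|\ell|\le M$. For $t_i\le t<t_{k_*}$,
\[
|Z(t)-Z(t_i)|\ls N\Lg_i^{-1/2}+\sum_{i\le k<k_*}\beta_k.
\]
\end{prop}

\begin{proof}
Here $\tau_k\sim\la_k\Lg_k$ and $|\hn_k|\sim1/\Lg_k$. We work on finitely many steps before $k_*$, and let $N_1=N+\sup|Z|$ over them. Put $y_k=\tau_k\|\delta\nu\|_{I_k}$ and $g_k=\tau_k\sup_{I_k}G$.

\textbf{Step 1:} \emph{Rough bounds.} Vary the identity behind \eqref{eq:law}, on $[t_0,t]$ with $t\in I_k$ and $w=t-i\sigma_k$. Let $\cA$ be the operator \eqref{eq:A} on $I_k$. By \eqref{eq:diag}, \eqref{eq:S}, \eqref{eq:R} and Lemma~\ref{lem:decay},
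\begin{equation}\label{eq:dlaw}
\tau_k\|\cA\delta\nu-\Psi\|_{I_k}\ls\beta_k+\sum_{j\le k}\frac{\tau_k}{\tau_j}\big(y_j+\la_j^{1/30}g_j\big),
\end{equation}
where
\[
\Psi(t)=2\nu\Re\frac{\delta\zeta}\zeta+\int_{t_0}^t\frac{|\nu|^2\,\overline{\delta\zeta}}{\bar\zeta^2}dt'.
\]
The terms $y_j$ come from $\delta(|\nu|^2)/\bar\zeta$, from the kernel $1/(w-t')$ on the earlier steps (with Hilbert's inequality for $j=k-1$), and from the bounded operators dropped in passing to $\cA$. We have $\tau_k\|\Psi\|_{I_k}\ls N_1/\Lg_k$ and $\Lg_ky_k\ls\tau_k\|\cA\delta\nu\|_{I_k}$. Lemma~\ref{lem:en} gives
\[
g_k\ls\Lg_kN_1+\sum_{j\le k}\frac{\tau_k}{\tau_j}\big(\Lg_jy_j+\la_j^{1/30}g_j\big).
\]
By \eqref{eq:geo}, $\sum_{j\le k}\frac{\tau_k}{\tau_j}\Lg_j^l\ls_l\Lg_k^l$ for each integer $l$. Take the maximum of $\Lg_ky_k+g_k/\Lg_k$ over $k$ and absorb the sums. This maximum is $O(N_1)$. Inserting this in \eqref{eq:dlaw} gives
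\begin{equation}\label{eq:yg}
g_k\ls\Lg_kN_1,\qquad y_k\ls\beta_k/\Lg_k+N_1/\Lg_k^2.
\end{equation}

\textbf{Step 2:} \emph{Cancellation.} By \eqref{eq:mod}, $\int_{I_j}|\delta\zeta'|dt\ls y_j+N_1/\Lg_j^2$. In $\Psi$, replace $\nu$ by $\hn_k$, $\bar\nu$ by $\bar\zeta'$, and $\delta\zeta$ by $\delta\zeta(t_k)$. The integral can then be evaluated. Its value at the upper endpoint cancels half of the first term, and what remains is $f=\hn_k\,\delta\zeta(t_k)/\zeta(t)$. By \eqref{eq:inc} and \eqref{eq:one},
\[
\tau_k\|\Psi-f\|_{I_k}\ls r_k\coloneqq N_1\tilde d_k+\sum_{j\le k}e^{-c(k-j)}y_j+\frac{\tau_k}{\tau_0}\frac{N_1}{\Lg_k}.
\]
The last term here comes from the lower endpoint. From $|f(t)-f(t')|\le|t-t'|^{1/2}\|f'\|_{L^2(I_k)}$ we get $\tau_k\|\cA f-\log(\tau_k/\la_k^2)f\|_{I_k}\ls N_1/\Lg_k$. So \eqref{eq:dlaw}, the lower bound for $\cA$, and \eqref{eq:mod} give
\[
\int_{I_k}|\Lg\,\delta\zeta'-f|\,dt\ls\beta_k+r_k.
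\]
Now $Z'=\Lg\,\delta\zeta'-\Re(\zeta'/\zeta)\delta\zeta$. Up to the same error in $L^1(I_k)$, this equals $i\Im(\hn_k/\zeta)\,\delta\zeta(t_k)$. By \eqref{eq:str}, the latter has $L^1(I_k)$-norm $O(N_1\tilde d_k+N_1\Lg_k^{-1}e^{-c(k_*-k)})$.

Sum over $k\ge i$, using \eqref{eq:sum} and \eqref{eq:yg}. This gives the assertion with $N_1$ in place of $N$. Since $|Z(t_0)|\ls N$, the case $i=0$ shows that $N_1\ls N$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:6}

\subsection{Proof of Theorem~\ref{thm:2}}
After fixing $M$, we move the time origin close to the blow-up time. The standing assumptions then hold on $[0,T)$, and $T\le\frac12$. The flow up to the new origin is a local diffeomorphism of $H^1$. By Lemma~\ref{lem:F}, $F$ is continuous at $w=T$, and it depends continuously on the $H^s$ datum, uniformly for $|w|\le2$.

\textbf{Step 1:} \emph{Existence of $\ell$.} Suppose that the quantity in \eqref{eq:ell} does not tend to $0$. Since $\la\ls T-t$, there are times $t_0\to T$ with $T-t_0\le C\la_0\Lg_0$. We may assume $M\gg C$. Moving $t_0$ forward, we may also assume that $\la\le\la_0$ on $[t_0,T)$.

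Let $t_0+\tau$ be the first time at which $|\zeta-\zeta_0|=\la_0/10$. Proposition~\ref{prop:step} gives $\zeta(t_0+\tau)-\zeta_0=\tau\hn+o(\la_0)$. The maximality of $\la_0$ forces $\Re(\zeta_0/\hn)<0$. Let $\ell_0$ have the argument of $-\hn$ and the modulus $\la_0\Lg_0/(10\tau)$. For $t_0$ close to $T$, the solution is $(\ell_0,\mu)$-incoming with $\omega=0$. By Proposition~\ref{prop:pass}(3) and the maximality of $\la_0$, we have $k_*=\infty$. By parts (1) and (2) and the continuity of $F$, $p_k$ converges to a nonzero limit $-\ell$, and \eqref{eq:ell} holds.

\textbf{Step 2:} \emph{Nearby solutions.} Let $\ell\ne0$, and take $M$ with $M^{-1}\le|\ell|\le M$. For every $\mu$, the solution $u$ is $(\ell,\mu/2)$-incoming at $t_k$ once $k$ is large. Hence all data in some neighborhood $\mathcal O_\mu$ of $u_0$ are $(\ell,\mu)$-incoming at that time. For $\mu=2^{-j}$, choose these neighborhoods to be decreasing with intersection $\{u_0\}$. For a datum other than $u_0$, take $\T$ from the smallest neighborhood containing it. By Remark~\ref{rem:T}, \eqref{eq:line} holds with this $\T$ on each $\mathcal O_\mu$, and $\T\to T$ as the datum tends to $u_0$. This proves \eqref{eq:rot}. Proposition~\ref{prop:pass} for one fixed $\mu$ gives the assertions on blow-up and existence, with $\mathcal M=\{\Im\T=0\}$ and $\mathcal O_\pm=\{\pm\Im\T>0\}$.

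\textbf{Step 3:} \emph{Differentiability.} At a point of $\mathcal M$, Proposition~\ref{prop:Z} shows that $Z(t)$ converges at the blow-up time. The limit $Z_\infty[f]$ is a bounded real-linear function of the direction $f\in H^1$. The same proposition shows that, for data near that point and $t_i\le t<t_{k_*}$, the operator $Z(t)-Z(t_i)$ is uniformly small when $i$ is large. For fixed $i$, $Z(t_i)$ depends continuously on the datum. Thus $Z_\infty$ is continuous on $\mathcal M$, as is $\ell$ by \eqref{eq:rot}. We claim that
\begin{equation}\label{eq:dT}
\T(u_0+f)=T+Z_\infty[f]/\ell+o(\|f\|_{H^1})\qquad\text{as }\|f\|_{H^s}\to0.
\end{equation}
Let $x=K\|f\|_{H^1}$ with $K$ a large constant, and let $t=T-x$. Let $\Xi(\vartheta)$ be the value of $\zeta\Lg$ at time $t$ for the datum $u_0+\vartheta f$. Then $\Xi(0)=\ell x+o(x)$. As long as $|\Xi(\vartheta)-\ell x|\le|\ell|x/2$, we have $t<t_{k_*}$, and \eqref{eq:line} bounds $\la$ from below up to time $t$. Moreover $\Xi'(\vartheta)=Z(t)(1+O(1/\Lg))=Z_\infty[f]+o(x)$. By continuity this holds on all of $[0,1]$. So $\Xi(1)=\ell x+Z_\infty[f]+o(x)$, and comparison with \eqref{eq:rot} gives \eqref{eq:dT}. Put $\fn=\Im(Z_\infty/\ell)$.

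\textbf{Step 4:} \emph{The functional $\fn$ is nonzero.} Fix a nonzero $\psi\in C_c^\infty(1,2)$ with $\psi\ge0$. At a time $t_0$ at which $u$ is $(\ell,\mu)$-incoming, take $\delta u=iQ_\zeta+c\psi(r/\la)$. Then $\delta\zeta=i\zeta$, and for $|c|\ls1$,
\[
|\delta v|\ls|Q_\zeta|+|z|\la^{3/4}(\la+r)^{-3/4}.
\]
The real-linear map $c\mapsto\int hL_u(c\psi(\cdot/\la))$ differs by $o(1)$ from the same map with $L_{Q_\zeta}$. Up to phase rotation, the latter is
\[
c\mapsto2^{-1/2}\Big(\Re c\int\psi Q-i\Im c\int\psi\Lambda Q\Big),
\]
which is invertible. So we can choose $c=O(1)$ with $\int h\,\delta v=0$. Then $G(t_0)\ls1$, and
\[
|\delta\cP(t_0,w)|\ls\int_0^\infty|\delta v||\m-1|\,dr\ls(\la_0^2/|w-t_0|)^{1/8}.
\]
Hence $N\ls\tau_0$ and $\sum\beta_k\ls\mu\tau_0$. Proposition~\ref{prop:Z} gives $Z_\infty=i\ell(T-t_0)(1+O(\mu))$, so $\fn>0$ in this direction. The linearized flow is invertible on $H^1$, and $H^s$ is dense in $H^1$. Thus $\fn\ne0$ on $H^s$.

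\textbf{Step 5:} \emph{The hypersurface.} Choose $f_0\in H^s$ with $\fn[f_0]=1$ at $u_0$. Consider the segments $u_0+f+\vartheta f_0$, $|\vartheta|\le\vartheta_0$, where $f\in\ker\fn$ and $\|f\|_{H^s}\ll\vartheta_0\ll1$. By \eqref{eq:dT}, $\Im\T$ is negative at the lower end and positive at the upper end. Its sign is locally constant off $\mathcal M$. By \eqref{eq:dT} at the other points of $\mathcal M$ and Remark~\ref{rem:T}, the sign changes from negative to positive at every zero. So there is exactly one zero $\vartheta(f)$, and it is continuous in $f$ because $\mathcal O_\pm$ are open. Applying \eqref{eq:dT} to two points of the graph shows that $\vartheta(f)$ is differentiable, with derivative $-\fn/\fn[f_0]$. This is continuous by Step~3. \qed

\subsection{Proof of Theorem~\ref{thm:1}}
Write $L=|\log b|$.

\textbf{Step 1:} \emph{The data.} Since $L_Q(ib\frac{r^2}4Q+\eta\rho)=(ib+\eta)\frac r2Q$, we have $\D_PP=-(ib+\eta)\chi_{B_1}\frac r2Q+E$. The error $E$ consists of the commutator with the cutoff and the nonlinear terms, and
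\[
|E|\ls\frac br\mathbf 1_{r\sim B_1}+\frac{bL^2}{r^3}\mathbf 1_{r\ge B_1}+\frac{b^2L^2}{1+r}\mathbf 1_{r\le2B_1}.
\]
Thus $E=O(b)$ in $L^2(rdr)\cap L^1(dr)$. Adding $\varepsilon_0$ to $P$ changes $\D_PP$ by $O(bL^{-2})$ in $H^\varsigma$. Rescale the datum to $u_0=\hl^{-1}(P+\varepsilon_0)(\cdot/\hl)$ with $\hl=bL$, and put $\ell_0=1-i\eta/b$. Then $\zeta(0)=\hl(1+O(b))$ and
\begin{equation}\label{eq:data}
v(0)=-\frac{\ell_0}L\chi_{\hl B_1}h+v_a+v_b,
\end{equation}
where $\|v_a\|+\|v_a\|_{L^1(dr)}\ls L^{-1}$ and $\|v_b\|+\hl^\varsigma\|v_b\|_{H^\varsigma}\ls L^{-3}$. The same bounds hold for $b\rd_\eta v_a$ and $b\rd_\eta v_b$.

In particular $\|v\|\ls L^{-1/2}$, so $a\ls L^{-1/2}$. For $t_0=0$ and $w$ in the range of (I3), we have $b^{-1}\ls|w|/\hl^2\ls b^{-1}L^6$. Split the main term of \eqref{eq:data} at $r=\hl b^{-1/2}$ and use Lemma~\ref{lem:F} for $v_b$. This gives $F(w)=-\ell_0+O(L^{-1}\log L)$. So $u$ is $(\ell_0,\mu)$-incoming at time $0$, with $\omega=0$, $\mu=2L^{-1/4}$, and an absolute constant $M$.

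\textbf{Step 2:} \emph{Existence and uniqueness of $\eta^*$.} By \eqref{eq:line} at $t=0$, $\T=(1+O(\mu))\hl L/\ell_0$. So $\Im\T$ has the sign of $\eta$ when $|\eta|\gg\mu b$. By Remark~\ref{rem:T} it vanishes for some $\eta$, and every zero satisfies $|\eta|\ls\mu b$.

At a zero, consider the direction $iu_0+b\rd_\eta u_0$. It has $\delta\zeta(0)=i\hl(1+O(b))$ and $G(0)\ls1$. Since $i\ell_0+b\rd_\eta\ell_0=\eta/b$, \eqref{eq:data} and Lemma~\ref{lem:F} give $|\delta F(w)|\ls\mu$ for $|w|\le2$. By Proposition~\ref{prop:Z}, $Z_\infty=i\hl L(1+O(\mu))$ in this direction. On the other hand, $Z_\infty[iu_0]=\lim i\zeta\Lg=0$. As $\ell=1+O(\mu)$, we conclude that $\fn[\rd_\eta u_0]>0$.

So the sign of $\Im\T$ changes from negative to positive at every zero, and the zero $\eta^*$ is unique. It is $C^1$ in $(b,\varepsilon_0)$ by Theorem~\ref{thm:2} and the implicit function theorem. Undoing the scaling and using \eqref{eq:SR} gives the first and third assertions.

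\textbf{Step 3:} \emph{The pseudoconformal vector field.} Let $\eta\ne\eta^*$, and return to the original scale. By Proposition~\ref{prop:pass}(3), the solution exists up to a time $t_1\sim L^5/b$ at which $\la(t_1)\sim bt_1$.

From $A_u(ru)=ru_1$ and $A_u^*(ru_1)=r\D_u^*u_1-2u_1$, we see that $J=tu_1-\frac i2ru$ solves $i\rd_tJ=(-\Delta_1+W)J$. Since $ru\notin L^2$, we subtract a tail. Let
\[
\psi=(1-\chi)e^{it\Delta}\big(\varepsilon_0+(1-\chi_{b^{-2}})Q\big),\qquad\tilde J=J+\tfrac i2r\psi.
\]
The free wave here is $O(bL^{-2})$ in $H^1$, and $\|\tilde J(0)\|\ls L^2$. We have
\[
(i\rd_t+\Delta_1-W)\tilde J=\tfrac i2\big(r(i\rd_t+\Delta)\psi+2\rd_r\psi-rW\psi\big).
\]
The conservation laws give $r|W|\ls1$ on $r\ge1$. So the right side is $O(bL^{-2})$ in $L^2$. Also $W\tilde J\in L^1_{t,\mathrm{loc}}L^2$, so $\tilde J$ stays in $L^2$ by Duhamel's formula. As $W$ is real, $\|\tilde J(t)\|\ls L^2+tbL^{-2}$ on the whole lifespan. For fixed $K$ it follows that
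\begin{equation}\label{eq:J}
t^{-1}\|J(t)\|_{L^2(r\le Kbt)}\ls bL^{-2}\qquad(t\ge t_1).
\end{equation}

\textbf{Step 4:} \emph{Scattering.} Let $0\le\Omega\le1$ be smooth, supported in $[1/K,K]$, and equal to $1$ on $[2/K,K/2]$. We have $\|u\|^2=\|Q\|^2+o(1)$ and $\la(t_1)\sim bt_1$. By Proposition~\ref{prop:dec}, $\int(1-\Omega(\frac r{bt}))|u|^2$ is $O(K^{-2})+o(1)$ at $t=t_1$. Local conservation of charge and \eqref{eq:J} give
\[
\frac d{dt}\int\Omega\Big(\frac r{bt}\Big)|u|^2=\frac2{bt^2}\int\Omega'\Big(\frac r{bt}\Big)\Im(\bar uJ)=O_K\Big(\frac1{tL^2}\Big).
\]
So the same bound holds on the part of $[t_1,t_2]$ within the lifespan, where $t_2=L^2/b^2$. Blow-up would concentrate the charge of $Q$ at the origin. Hence $u$ exists up to $t_2$.

Let $f=\Omega(\frac r{bt_2})e^{-ir^2/4t_2}u(t_2)$. Then $u(t_2)-e^{ir^2/4t_2}f$ is $O(K^{-1})+o(1)$ in $L^2$. By \eqref{eq:J}, $\|\rd_rf\|\ls_KbL^{-2}+(bt_2)^{-1}$. The pseudoconformal symmetry of the free flow and the Gagliardo--Nirenberg inequality give
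\[
\|e^{it\Delta}(e^{ir^2/4t_2}f)\|_{L^4(t\ge0)}^4=\|e^{it\Delta}f\|_{L^4(0\le t\le t_2)}^4\ls t_2\|\rd_rf\|^2\ls_KL^{-2}.
\]
Take $K$ large and then $b^*$ small. By the local theory, $u$ is a global forward $L^2$ solution and scatters. Continuity in $L^2$ excludes concentration of charge, so $u$ also stays in $H^1$. \qed

\subsection{Proof of Theorem~\ref{thm:3}}
Fix a small $b$, and use the rescaled data above with $\varepsilon_0=0$. For $|\eta|\le b$ and $T'\in[C^{-1}\hl L,C\hl L]$, add to them the tail
\[
\sqrt2\,\ell_0T'(1-\chi_R)\,r^{-2}(\log r)^{-\alpha}e^{-ir^2/4T'}.
\]
Since $\alpha>\frac12$, the tail tends to $0$ in $H^1$ as $R\to\infty$. It changes $v(0)$ by
\[
-\tfrac12\ell_0(1-\chi_R)\,r^{-1}(\log r)^{-\alpha}e^{-ir^2/4T'}+O(r^{-3}\mathbf 1_{r\ge R}).
\]
Let $R'=\max\{R,|1/w-1/T'|^{-1/2}\}$. In the integral defining $F$, expand the exponential for $r\le R'$ and integrate by parts for $r\ge R'$. This shows that $F$ changes by $-\ell_0\omega(w)+O((\log R)^{-\alpha})$, where
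\[
\omega(w)=\int_R^{R'}(\log r)^{-\alpha}\frac{dr}r\ge0.
\]
For large $R$ we have $\omega(w_0)=0$, and all these solutions are $(\ell_0,2\mu)$-incoming at time $0$ with weight $\omega$.

Let $\mathcal B$ be the set of parameters $(\eta,T')$ for which $k_*=\infty$. Off $\mathcal B$, consider the sign of $\Im(\zeta_{k_*}/\ell_0)$. By \eqref{eq:one}, $\zeta/\ell_0$ moves to the left almost horizontally. So the sign is $\pm$ exactly when, for some $t$, $\Re(\zeta/\ell_0)>0$ on $[0,t]$ and $\pm\arg(\zeta(t)/\ell_0)>\frac12$. Both conditions are open, and they hold for $\eta=\pm b$ respectively. Thus $\mathcal B$ is closed and nonempty, and the distance to $\mathcal B$ multiplied by this sign is a continuous function $\Phi$.

On $\mathcal B$, the blow-up time $T$ is continuous, because $T-t_k\ls\tau_k\to0$ uniformly. It is comparable to $\hl L$ with absolute constants, so it lies in the range of $T'$ if $C$ is large. Extend $T$ continuously to the parameter rectangle, with values in that range. By the Poincar\'e--Miranda theorem, $(\Phi,T-T')$ has a zero. The corresponding solution blows up at time $T'$.

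For this solution $|w_k-T'|\sim\tau_k$, so $\omega(w_k)=(1+o(1))\frac1{1-\alpha}\big(\frac12|\log\tau_k|\big)^{1-\alpha}$. Proposition~\ref{prop:pass}(1) and (2) give the stated rate. At the original scale, the data are as close to $Q$ in $H^1$ as we wish when $b$ is small and $R$ is large. \qed

\end{document}
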